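\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,top=2.5cm,bottom=2.5cm,inner=3.2cm,outer=3.2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainresult}{Main result}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Kom}{\mathfrak{K}}
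\newcommand{\Cst}{\ensuremath{\mathrm{C}^*}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\colim}{colim}

\title{An Oka principle for operator algebras and self-duality of $\EE$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Outside the bootstrap class, the $\K$-theory of a \Cst-algebra does not determine its $\EE$-theory. We show that $\K$-theory with coefficients always does.

For separable \Cst-algebras $A,B$, every natural transformation $\K_0(A\otimes_{\max}-)\to\K_0(B\otimes_{\max}-)$ comes from an element of $\EE(A,B)$, which is unique up to phantom morphisms. Every continuous homology theory with countable values has the form $\K_0(-\otimes_{\max}D)$. On the level of spectra, the $\EE$-theory category of all \Cst-algebras, separable or not, is equivalent to its own dual. These results need no nuclearity, exactness or UCT assumption, and they hold equivariantly for all countable discrete groups.

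The main tool is an Oka principle which implies that every unital operator algebra has the same $\K$-theory as its maximal \Cst-cover. We also show that $\EE$-theory, although self-dual, is not rigid. This answers a question of Bunke and D\"unzinger.
\end{abstract}

\tableofcontents

\section{Introduction}

An element of $\EE(A,B)$ induces homomorphisms
\[\K_*(A\otimes Y)\to\K_*(B\otimes Y)\]
which are natural in the coefficient algebra $Y$, where $\otimes$ is the maximal tensor product. Producing such homomorphisms is what bivariant $\K$-theory is mostly used for. One would therefore like to know whether all natural transformations arise in this way, and how much they remember about the element that induced them.

For $A$ in the bootstrap class, the answer is provided by the universal coefficient theorems of Rosenberg--Schochet \cite{RS} and Dadarlat--Loring \cite{DL96}. Since the work of Skandalis \cite{Skandalis} it is known that this class does not contain all separable \Cst-algebras. In general, $\EE$-theory is described either by cycles or by a universal property. The cycles are the asymptotic morphisms of \cite{CH,GHT}, which Wulff \cite{Wulff} generalized in order to obtain both products and long exact sequences for non-separable algebras. The universal property goes back to Higson \cite{Higson} and was lifted to stable $\infty$-categories in \cite{Bunke,BD}.

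The closest predecessor of our work is the theorem of Bunke and D\"unzinger \cite{BD} that the $\infty$-category $\bE$ of $\EE$-theory is dualizable. Its dual is the category of continuous homology theories on \Cst-algebras, and they deduce that these theories jointly detect $\EE$-equivalences. This does not tell us what the homology theories are. If $\bE$ were rigid, they would be exactly the functors $\K(A\otimes-)$. Efimov proved rigidity for the algebraic counterpart of $\bE$, the category of localizing motives (\cite{Efimov}, see \cite{MuNi} for the analogy), but for $\bE$ itself the question was left open in \cite{BD}.

\emph{We prove that the continuous homology theories are exactly the functors $\K(A\otimes-)$ and that $\EE$-theory consists exactly of the transformations between them, even though $\bE$ turns out not to be rigid.}

\subsection{The obstacle to duality and the idea for getting around it}

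A Spanier--Whitehead dual of $A$ (cf.\ \cite{KS}) is a \Cst-algebra $D$ with classes $\eta\in\K_0(A\otimes D)$ and $e\in\EE(A\otimes D,\C)$ which induce mutually inverse maps between $\EE(A,B)$ and $\K_0(B\otimes D)$. Without a finiteness condition on $A$, one can only hope to write $A$ as a limit of algebras $A_n$ and to find maps
\begin{equation}\label{eq:intro}
\EE(A,B)\longrightarrow\K_0(B\otimes D_n)\xrightarrow{\ \varepsilon\ }\EE(A_n,B)
\end{equation}
whose composition is the restriction. We will see that property (T) prevents $\varepsilon$ from being the product with a class $e$. Paschke duality and localization algebras \cite{DWW} do not help either, because the algebras they provide are not tensor products with $B$. We thus need a different way of turning a $\K$-theory class of $B\otimes D_n$ into an approximate representation of $A$ in $B$.

Approximate representations are tuples $W=(W_1,\dots,W_n)$ of matrices over $B$ which satisfy a polynomial inequality $\|r(W)\|<1$. We relate them to $\K$-theory in three steps.

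First, a Hahn--Banach argument converts the inequality, up to similarity, into the invertibility of a linear pencil $1-\sum_iW_i\otimes z_i$. The $z_i$ are elements of an auxiliary \Cst-algebra $Z$ and do not depend on $B$ or $W$.

Second, by Higman's linearization trick such pencils describe all of the $\K_1$-group of the closed subalgebra of $B\otimes Z$ generated by the elements $b\otimes z_i$. It is essential that we do not adjoin the adjoints $z_i^*$, because they would bring in further pencils which have nothing to do with the inequality.

Third, we have to get from this non-selfadjoint algebra back to a \Cst-algebra. Thinking of the former as an algebra of holomorphic functions, we need an Oka principle. We prove that the $\K$-theory does not change if the adjoints are added in a sufficiently free way, and that this can be done uniformly in $B$. The resulting \Cst-algebra is the $D_n$ of \eqref{eq:intro}, up to suspension.

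\subsection{Main results and open questions}

Let $G$ be a countable discrete group. For $G$-\Cst-algebras $A,Y$ we define
\[\PP_i(A,Y)\coloneqq\K_i\bigl((A\otimes Y)\rtimes G\bigr)\,,\qquad\PP\coloneqq\PP_0\,,\]
using the maximal tensor product and the full crossed product.

\begin{mainresult}
Let $A,B$ be separable $G$-\Cst-algebras.
\begin{enumerate}
\item Every natural transformation $\PP(A,-)\to\PP(B,-)$ is induced by an element of $\EE_G(A,B)$. This element is unique up to phantom morphisms, and it is invertible if the transformation is (Theorem~\ref{thm:full}).
\item There is a tower $D_0\leftarrow D_1\leftarrow\cdots$ in $\EE_G$, depending only on $A$, such that $\PP(A,-)\cong\varinjlim_n\EE_G(D_n,-)$ and such that there is a natural exact sequence
\[0\to{\varprojlim}^1\,\PP_1(B,D_n)\to\EE_G(A,B)\to\varprojlim\PP_0(B,D_n)\to0\]
(Theorems~\ref{thm:milnor} and~\ref{thm:colim}).
\item Every homological functor from $\EE_G$ to countable abelian groups which preserves countable direct sums is isomorphic to $\PP(-,D)$ for a separable $G$-\Cst-algebra $D$, which is unique up to $\EE_G$-equivalence (Theorem~\ref{thm:brown}).
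\item The spectrum valued version of $\PP$ is an equivalence between the $\infty$-category of $\EE$-theory of all $G$-\Cst-algebras and the $\infty$-category of continuous homology theories on them (Theorem~\ref{thm:selfdual}).
\end{enumerate}
\end{mainresult}

The phantom morphisms are the closure of zero in the topology of Carri\'on and Schafhauser \cite{CS,BD}. Hence the first statement computes their Hausdorff quotient of $\EE(A,B)$ in terms of $\K$-theory alone, as the multicoefficient theorem \cite{DL96} does in the bootstrap class. Other Milnor sequences and descriptions of $\EE$-theory by approximate representations can be found in \cite{Carrion,BunkeGC}. The new feature of the second statement is that its outer terms are $\K$-groups of tensor products.

The fourth statement gives an intrinsic meaning to the $\EE$-theory of non-separable algebras in the sense of \cite{BD}. The composition product is composition of natural transformations, and the long exact sequences are those of $\K$-theory. We do not compare this theory with the model of \cite{Wulff} when the first variable is non-separable.

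Section~\ref{sec:applications} contains two applications. Kirchberg algebras are classified by $\K$-theory with coefficients, whether or not they satisfy the UCT. Also, the Baum--Connes conjecture with coefficients for full crossed products holds only if the Dirac morphism is invertible in $\EE_G$. The failure of rigidity is proven in Section~\ref{sec:rigid}.

Our coefficient algebras are universal constructions and far from nuclear. In particular, our results do not decide the UCT problem.

\begin{question}
If $A$ is nuclear, can the algebras $D_n$ be chosen nuclear?
\end{question}

Discreteness of $G$ is used to write elements of crossed products as finite sums of homogeneous ones.

\begin{question}
Does the main result hold for second countable locally compact groups?
\end{question}

\section{Notation and facts about $\EE$-theory}\label{sec:notation}

Throughout, $G$ is a countable discrete group. Unless we say otherwise, \Cst-algebras are separable, ungraded and equipped with a $G$-action, and $*$-homomorphisms are equivariant. We write $SA$ for the suspension, $A^+$ for $A$ with a new unit adjoined and $u_g$ for the canonical unitaries of a crossed product. The notation $a>0$ means that $a$ is positive and invertible. A morphism $f$ in either variable of $\PP_i$ induces a map $f_*$. The functors $\PP_i$ are symmetric and take countable values, and in each variable they are homological and preserve inductive limits.

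The following facts are taken from \cite{GHT} and \cite{BD}.
\begin{enumerate}
\item[(E1)] $\EE_G$ is the homotopy category of a stable $\infty$-category $\bE^G_\sep$ with countable colimits, which is a localization of the category of separable $G$-\Cst-algebras. In particular, a transformation between functors on $\EE_G$ is natural as soon as it is natural under $*$-homomorphisms.
\item[(E2)] Sequential inductive limits of \Cst-algebras are colimits in $\bE^G_\sep$. For each sequential colimit $A=\colim A_n$ there is the Milnor sequence
\[0\to{\varprojlim}^1\,\EE_G(A_n,SB)\to\EE_G(A,B)\to\varprojlim\EE_G(A_n,B)\to0\,.\]
\item[(E3)] Call $c\in\EE_G(A',A)$ \emph{compact} if for every morphism $f\colon A\to\colim B_n$ into a sequential colimit, $fc$ factors through some $B_n$. (In \cite{BD} this is called weakly compact.) The compact morphisms form an ideal, and every object is the colimit of a sequence of compact morphisms.
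\end{enumerate}
A morphism $f$ is a \emph{phantom} if $fc=0$ for all compact $c$.

Let $\tilde A\coloneqq A\otimes\Kom(\ell^2G)$, where $G$ acts on the matrix units by $g(e_{h,k})=e_{gh,gk}$. We identify $\tilde A$ with $A$ in $\EE_G$. There is an isomorphism
\begin{equation}\label{eq:stab}
\tilde A\rtimes G\cong(A\rtimes G)\otimes\Kom(\ell^2G)\,,\qquad(a\otimes e_{h,k})u_g\mapsto u_h^*au_k\otimes e_{h,g^{-1}k}\,.
\end{equation}
Accordingly, the identification $\K_*(A\rtimes G)\cong\K_*(\tilde A\rtimes G)$ is induced by the corner embedding
\begin{equation}\label{eq:corner}
au_g\mapsto(a\otimes e_{1,g})u_g\,.
\end{equation}

We will use the following consequence of partitions of unity twice.

\begin{lem}\label{lem:selection}
Let $V_t$, $t\in[0,1]$, be non-empty convex subsets of a normed space such that each point of $V_t$ lies in $V_s$ for all $s$ close to $t$. Then any $v_0\in V_0$ and $v_1\in V_1$ are joined by a continuous path with $v_t\in V_t$ for all $t$.\qed
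\end{lem}

\section{Linear pencils}\label{sec:pencils}

This section is a variation on Higman's trick \cite{Higman}, which is familiar in $\K$-theory from the proof of Bott periodicity in \cite{AB}. For elements $v_i$ of a ring and a word $\alpha=i_1\dots i_k$ we write $v^\alpha=v_{i_1}\cdots v_{i_k}$ and $|\alpha|=k$.

\begin{lem}\label{lem:higman}
Let $v_1,\dots,v_n$ and $p_\alpha$, $1\leq|\alpha|\leq d$, be elements of a unital ring and let $p=\sum p_\alpha v^\alpha$. Define matrices indexed by the words of length less than $d$ by
\[N_i\coloneqq\sum_{|\alpha|<d-1}e_{i\alpha,\alpha}\,,\qquad L_i\coloneqq N_i+\sum_{|\alpha|<d}p_{i\alpha}e_{\emptyset,\alpha}\,.\]
Then $1-\sum L_iv_i=T\cdot(1-\sum N_iv_i)$, where $\sum N_iv_i$ is nilpotent, $T$ agrees with the identity matrix outside of the row $\emptyset$, and $T_{\emptyset,\emptyset}=1-p$. In particular, $1-\sum L_iv_i$ is invertible if and only if $1-p$ is.
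\end{lem}

\begin{proof}
The matrix $\sum N_iv_i$ increases the word length, so it is nilpotent, and the $(\alpha,\emptyset)$-entry of $(1-\sum N_iv_i)^{-1}$ is $v^\alpha$. Take
$T=1-(\sum_{i,\alpha}p_{i\alpha}v_ie_{\emptyset,\alpha})(1-\sum N_iv_i)^{-1}$.
\end{proof}

Note that the $L_i$ depend only on the coefficients $p_\alpha$ and that no commutation relations were needed.

\begin{defn}\label{defn:pencil}
Let $B\subset R$ be a unital inclusion of \Cst-algebras and let $v=(v_i)_{i\in I}$ be a family in $R$ with $v_iB=Bv_i$. Denote by $J$ the closed linear span of all $bv^\alpha$ with $b\in B$ and $|\alpha|\geq1$. It is a Banach algebra.

A \emph{pencil} of size $N$ is a finitely supported family $W=(W_i)_{i\in I}$ in $M_N(B)$. We write $W\cdot v\coloneqq\sum W_iv_i$ and call $W$ \emph{regular} if $1-W\cdot v$ is invertible in $M_N(J^+)$. Two regular pencils are \emph{stably homotopic} if, after adding zero blocks, they are joined by a continuous path of regular pencils with a common finite support.
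\end{defn}

\begin{prop}\label{prop:pencils}
The map $W\mapsto[1-W\cdot v]$ is a bijection from the set of stable homotopy classes of regular pencils onto $\K_1(J)$. It takes block sums to sums.
\end{prop}

\begin{proof}
The group $\K_1(J)$ consists of the invertible elements of $1+M_N(J)$, $N\geq1$, modulo stabilization and homotopy. By density, every class has a representative $1-p$ with $p=\sum p_\alpha v^\alpha$ a finite sum and $p_\alpha\in M_N(B)$. Lemma~\ref{lem:higman} provides a pencil $L$. Both factors in the lemma are triangular matrices over $J^+$, so $L$ is regular, and scaling their off-diagonal entries to zero shows $[1-L\cdot v]=[1-p]$. This proves surjectivity.

Suppose that $W$ and $W'$ have the same class. After adding zero blocks, $1-W\cdot v$ and $1-W'\cdot v$ are joined by a path of invertibles. By polygonal approximation we may assume that it has the form $1-\sum_{1\leq|\alpha|\leq d}p_\alpha(t)v^\alpha$, where only finitely many letters occur, the $p_\alpha(t)$ are continuous, and the only non-zero coefficients at the endpoints are the $W_i$ and the $W_i'$, respectively. The lemma turns it into a path of regular pencils from $(N_i+W_ie_{\emptyset,\emptyset})_i$ to $(N_i+W'_ie_{\emptyset,\emptyset})_i$. Finally, the pencils $(sN_i+W_ie_{\emptyset,\emptyset})_i$ are regular for all $s\in[0,1]$, because the associated matrices are triangular with diagonal entries $1-W\cdot v,1,\dots,1$. The same holds for $W'$, and so $W$ and $W'$ are stably homotopic.
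\end{proof}

\section{The Oka principle}\label{sec:oka}

Oka principles in $\K$-theory are known for commutative Banach algebras, by the theorems of Arens--Royden and Novodvorskii (see \cite{BH}), and for algebras of analytic elements, by Bost \cite{Bost}. The one we need has a different hypothesis and a different proof. Separability plays no role before Proposition~\ref{prop:coefficient}.

\begin{defn}\label{defn:compression}
Let $D$ be a unital $G$-\Cst-algebra and let $1\in\cA\subset\cX\subset D$ be $G$-invariant, where $\cA$ is a closed subalgebra and $\cX$ is a selfadjoint subspace which generates $D$. We say that $(\cA,\cX)$ has the \emph{compression property} if the following holds. For every unital representation $\sigma$ of $D$ on a Hilbert space $H$ and every projection $P$ onto a $\sigma(\cA)^*$-invariant subspace, there is a representation $\sigma_0$ of $D$ on $PH$ with $\sigma_0(x)=P\sigma(x)|_{PH}$ for all $x\in\cX$.
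\end{defn}

Given a subspace $\mathcal V\subset D$ and a unital $G$-\Cst-algebra $B$, let $\mathcal V[B]$ be the closed linear span of all $(b\otimes v)u_g$ in $D[B]=(B\otimes D)\rtimes G$. Then $M_N(\mathcal V[B])=\mathcal V[M_N(B)]$, and $\cA[B]$ is a unital Banach algebra.

\begin{lem}\label{lem:accretive}
Assume that $(\cA,\cX)$ has the compression property and let $h\in\cX[B]$ be invertible in $D[B]$. Then there is $a\in\cA[B]$ with $\re(ah)>0$. Every such $a$ is invertible in $\cA[B]$.
\end{lem}

\begin{proof}
If there is no such $a$, then the real subspace $\{\re(ah)\mid a\in\cA[B]\}$ misses the open cone of positive invertible elements. By the Hahn--Banach theorem some state $\varphi$ of $D[B]$ vanishes on it. Replacing $a$ by $ia$ we see that $\varphi(ah)=0$ for all $a\in\cA[B]$.

Let $\xi\in H$ be the cyclic vector of the GNS representation and let $P$ be the projection onto the closure of $\cA[B]^*\xi$. Then $P\xi=\xi$ and $Ph\xi=0$. The subspace $PH$ is invariant under $\cA^*$, and $P$ commutes with $B$ and all $u_g$. The compression property yields a representation $\sigma_0$ of $D$ on $PH$. It commutes with $B$ and is covariant, because both can be checked on $\cX$. We obtain a representation of $D[B]$ on $PH$ in which $h$ acts as $Ph|_{PH}$. This operator annihilates $\xi$, contradicting the invertibility of $h$.

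Now let $\re(ah)>0$. Then $ah$ and hence $a$ are invertible in $D[B]$. Applying the first part to $a$ we find $a'\in\cA[B]$ with $\re(a'a)>0$. For small $s>0$ we have $\|1-sa'a\|<1$, so $a'a$ is invertible in $\cA[B]$. Thus $a^{-1}=(a'a)^{-1}a'\in\cA[B]$.
\end{proof}

\begin{thm}\label{thm:oka}
If $(\cA,\cX)$ has the compression property, then the inclusion induces an isomorphism $\K_1(\cA[B])\cong\K_1(D[B])$ for every unital $G$-\Cst-algebra $B$.
\end{thm}

\begin{proof}
We apply Proposition~\ref{prop:pencils} to $B\subset D[B]$ and the family $v$ of all $xu_g$ with $x\in\cX$ and $g\in G$. In this case $J=D[B]$.

Hence every class in $\K_1(D[B])$ is represented by an invertible $h\in M_N(\cX[B])$. If $a$ is as in the lemma, then the segment from $ah$ to $1$ consists of invertibles, so $[h]=[a^{-1}]$ comes from $\K_1(\cA[B])$.

For injectivity, represent a class in the kernel by an invertible $h_0\in M_N(\cA[B])$ of the form $1-W\cdot v$, which is possible by density. The pencil $W$ is stably homotopic to zero. After enlarging $N$ there is thus a path $h_t$ in $M_N(\cX[B])$ from $h_0$ to $1$ which is invertible over $D[B]$. The sets $\{a\in M_N(\cA[B])\mid\re(ah_t)>0\}$ are convex, and by Lemma~\ref{lem:accretive} they are non-empty and consist of invertibles of $M_N(\cA[B])$. Lemma~\ref{lem:selection} yields a path of such invertibles from $h_0^{-1}$ to $1$.
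\end{proof}

We record the basic special case. The maximal \Cst-cover $\mathrm C^*_{\max}(\cA)$ of a unital operator algebra \cite{Blecher} is the \Cst-algebra generated by $\cA$ to which all unital completely contractive representations extend.

\begin{cor}
For every unital operator algebra $\cA$, the inclusion induces an isomorphism $\K_*(\cA)\cong\K_*(\mathrm C^*_{\max}(\cA))$.
\end{cor}

\begin{proof}
The compression of a completely contractive representation to a coinvariant subspace is again one, so $(\cA,\cA+\cA^*)$ has the compression property. Apply the theorem with trivial $G$ to $B=\C$ and $B=\mathrm C(S^1)$ and use Bott periodicity for Banach algebras.
\end{proof}

The case we actually need is the following. Let $Z$ be a separable unital $G$-\Cst-algebra, $z_1,\dots,z_n\in Z$ and $g_1,\dots,g_n\in G$. For unital $B$ let
\[J_z(B)\subset(B\otimes Z)\rtimes G\]
be the Banach algebra $J$ of Definition~\ref{defn:pencil} for the family $v_i=z_iu_{g_i}$.

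\begin{prop}\label{prop:coefficient}
There are a separable $G$-\Cst-algebra $D$, a morphism $\pi\in\EE_G(D,Z)$ and isomorphisms $\K_1(J_z(B))\cong\PP_1(B,D)$ which are natural under unital $*$-homomorphisms and identify $\pi_*$ with the map induced by the inclusion $J_z(B)\subset(B\otimes Z)\rtimes G$.
\end{prop}

\begin{proof}
Let $\cA_0\subset\tilde Z$ be the closed algebra generated by all translates of the elements $z_i\otimes e_{1,g_i}$ and let $\cA=\C1+\cA_0\subset\tilde Z^+$. Let $D'$ be the universal unital \Cst-algebra generated by the image of a unital completely positive map $\iota\colon\tilde Z^+\to D'$ which is multiplicative on $\cA$ (cf.\ \cite{KW} for the case $\cA=\C$). It is separable, it carries a $G$-action making $\iota$ equivariant, and there is a $*$-homomorphism $\pi\colon D'\to\tilde Z^+$ with $\pi\iota=\id$. Put $D\coloneqq\pi^{-1}(\tilde Z)$, so that $D'=D^+$.

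The pair $(\iota(\cA),\iota(\tilde Z^+))$ has the compression property. Indeed, for $\sigma,P$ as in Definition~\ref{defn:compression} we have $P\sigma(\iota(a))=P\sigma(\iota(a))P$ for $a\in\cA$. Hence the compression of $\sigma\iota$ is unital, completely positive and multiplicative on $\cA$.

Maximal tensor products and full crossed products are functorial under equivariant unital completely positive maps (see \cite{BO}). Therefore $\iota$ induces a contraction $\tilde Z^+[B]\to D'[B]$ with a contractive left inverse. It restricts to an isometric isomorphism of Banach algebras $\cA[B]\cong\iota(\cA)[B]$. Theorem~\ref{thm:oka} now gives $\K_1(\cA[B])\cong\K_1(D'[B])$. Splitting off $\K_1(B\rtimes G)$ on both sides we obtain
\[\K_1(\cA_0[B])\cong\PP_1(B,D)\,,\]
and $\pi_*$ corresponds to the inclusion $\cA_0[B]\subset(B\otimes\tilde Z)\rtimes G$.

It remains to identify $\cA_0[B]$. The isomorphism \eqref{eq:stab} maps the translate $g(z_i)\otimes e_{g,gg_i}$ to $v_i\otimes e_{g,gg_i}$. It therefore maps $\cA_0[B]$ onto the closed span of all $bv^\alpha\otimes e_{g,h}$ with $|\alpha|\geq1$, which is the closure of an increasing union of matrix algebras over $J_z(B)$. Hence the corner embedding \eqref{eq:corner} induces an isomorphism $\K_1(J_z(B))\cong\K_1(\cA_0[B])$.
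\end{proof}

\section{From $\K$-theory classes to approximate representations}\label{sec:construction}

\subsection{Presentations}\label{sec:presentations}

We use a variant of the approximations by finitely presented algebras known from shape theory (cf.\ \cite{BD}). Let $C$ be a separable $G$-\Cst-algebra and choose a dense sequence $(x_i,g_i)_{i\geq1}$ in $C\times G$. For elements $W_i$ of any $G$-\Cst-algebra $B$ we write
\[\tilde W_i\coloneqq W_i\otimes e_{1,g_i}\in\tilde B\,,\qquad\hat W_i\coloneqq W_iu_{g_i}\in B\rtimes G\,.\]
The translates of the $\tilde x_i$ span a dense subspace of $\tilde C$.

By a \emph{$G$-polynomial} we mean a noncommutative polynomial over $\Q+i\Q$, possibly with constant term, in the variables $gX_i$, where $g\in G$ and $i\geq1$. It is evaluated in unitizations. Let $p_1,p_2,\dots$ be an enumeration of all $G$-polynomials with $\|p(\tilde x)\|<1$ and choose integers $s_i>\|x_i\|$. Let $r_n$ be the diagonal matrix whose entries are $X_1/s_1,\dots,X_n/s_n$ and those of $p_1,\dots,p_n$ which only involve translates of $X_1,\dots,X_n$. Note that $\|r_n(0)\|\leq\|r_n(\tilde x)\|<1$.

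Let $C_n$ be the universal $G$-\Cst-algebra generated by $X_1,\dots,X_n$ subject to $\|r_n(X)\|\leq1$. These algebras form an inductive system with compatible $*$-homomorphisms $c_n\colon C_n\to\tilde C$, $X_i\mapsto\tilde x_i$.

\begin{lem}\label{lem:presentation}
The $c_n$ induce an isomorphism $\varinjlim C_n\cong\tilde C$.
\end{lem}

\begin{proof}
In the unitization of the limit we have $\|p(X)\|\leq\|p(\tilde x)\|$ for all $G$-polynomials $p$. Hence $p(\tilde x)\mapsto p(X)$ extends to a unital contractive homomorphism on $\tilde C^+$. Such a map is automatically a $*$-homomorphism, and it is inverse to the given one on generators.
\end{proof}

There are only countably many possibilities for the matrices $r_n$, no matter what $C$ is. This has the following consequence.

\begin{cor}\label{cor:countable}
There is a countable set $\cS$ of separable $G$-\Cst-algebras such that every object of $\EE_G$ is a sequential colimit of members of $\cS$.\qed
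\end{cor}

\begin{lem}\label{lem:rhat}
For each $n$ there is a square matrix $\hat r$ of ordinary noncommutative polynomials in $n$ variables with $\|\hat r(0)\|<1$, such that for all unital $B$ and all $W\in B^n$
\[\|r_n(\tilde W)\|<1\iff\|\hat r(\hat W)\|<1\,.\]
\end{lem}

\begin{proof}
Choose a finite set $F\subset G$ which contains $g$ and $gg_i$ whenever $gX_i$ occurs in $r_n$. Define $\hat r$ by substituting the $F\times F$-matrix $X_i\otimes e_{g,gg_i}$ for $gX_i$ in $r_n$. The element $r_n(\tilde W)$ is the direct sum of a matrix over $M_F(B)$ and a scalar part of norm $\|r_n(0)\|<1$. Conjugation with the diagonal unitary $(u_h^*)_{h\in F}$ turns the first summand into $\hat r(\hat W)$, because $u_g^*\,g(W_i)\,u_{gg_i}=\hat W_i$.
\end{proof}

\subsection{Testing norm inequalities by invertibility}

The next lemma is a \Cst-algebraic form of a principle from robust control theory: stability under all structured perturbations is equivalent to contractivity after rescaling (cf.\ \cite{Shamma}, and \cite{ShSh} for an operator space version). Using the maximal tensor product ensures that the rescaling can be found inside of $B$.

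Let $U_k$ be the universal unital $G$-\Cst-algebra generated by the entries of a contractive $k\times k$-matrix $w$. We identify $\Gamma\in B$ with the diagonal matrix $\Gamma\cdot1_k$.

\begin{lem}\label{lem:similarity}
Let $B$ be unital and $T\in M_k(B\rtimes G)$. Then $1-wT$ is invertible in $M_k((B\otimes U_k)\rtimes G)$ if and only if there is a positive $\Gamma\in B$ with $\Gamma-T^*\Gamma T>0$. Such a $\Gamma$ is invertible and satisfies $\|\Gamma^{1/2}T\Gamma^{-1/2}\|<1$.
\end{lem}

\begin{proof}
The last sentence is clear. It implies that $1-wT$ is invertible, because $\Gamma$ commutes with $w$.

Suppose that there is no such $\Gamma$. Then the convex cone $\{\Gamma-T^*\Gamma T\mid0\leq\Gamma\in B\}$ misses the open cone of positive invertible elements, so some state of $M_k(B\rtimes G)$ is non-positive on it. The GNS construction gives a covariant representation of $B$ on a Hilbert space $H$ and a unit vector $\xi\in H^k$ with
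\[\|b\xi\|\leq\|bT\xi\|\qquad\text{for all }b\in B\,.\]
Hence $bT\xi\mapsto b\xi$ defines a contraction on the closure of $BT\xi$. Its extension by zero is a contraction $w_0$ on $H^k$ whose entries commute with $B$. The commutant of $B$ is invariant under conjugation with the $u_g$, so $w\mapsto w_0$ defines a representation of $(B\otimes U_k)\rtimes G$ on $H$. In this representation $(1-wT)\xi=0$.
\end{proof}

\subsection{Construction}

\begin{prop}\label{prop:key}
Let $C=SA$ be a suspension and let $c_j\colon C_j\to\tilde C$ be as in Section~\ref{sec:presentations}. For every $j$, every separable $Y$ and every $\kappa\in\PP_1(C_j,Y)$ there are a separable $D$, elements $\eta\in\PP_1(C,D)$ and $d\in\EE_G(D,Y)$, and a natural transformation $\varepsilon\colon\PP_1(-,D)\to\EE_G(C_j,-)$ such that
\[\varepsilon(\eta)=c_j\qquad\text{and}\qquad\varepsilon(\zeta)_*\kappa=d_*\zeta\quad\text{for all $B$ and all }\zeta\in\PP_1(B,D)\,.\]
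\end{prop}

\begin{proof}
\emph{Step 1: Representing $\kappa$.} By density, the image of $\kappa$ in $\PP_1(C,Y^+)$ is the class of an invertible element
\begin{equation}\label{eq:kappaC}
1-\sum_{i=1}^n(x_i\otimes y_i)u_{g_i}\,,\qquad y_i\in M_l(Y^+)\,.
\end{equation}
By \eqref{eq:corner}, replacing $x_i$ with $\tilde x_i$ gives a representative in $\PP_1(\tilde C,Y^+)$. We may enlarge $n$ by adding coefficients $y_i=0$. By Lemma~\ref{lem:presentation} we can thus assume that $n\geq j$ and that
\begin{equation}\label{eq:kappan}
1-\sum_{i=1}^n(X_i\otimes y_i)u_{g_i}
\end{equation}
is invertible and represents the image of $\kappa$ in $\PP_1(C_n,Y^+)$. It suffices to prove the proposition for $n$ and the image of $\kappa$ in $\PP_1(C_n,Y)$, because afterwards we can compose with $C_j\to C_n$. So let $j=n$.

\emph{Step 2: The algebra $D$.} Let $\hat r$ be as in Lemma~\ref{lem:rhat}, say of size $k$. Since $\|\hat r(0)\|<1$, we can write
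\[(1-w\hat r(0))^{-1}(1-w\hat r(X))=1-\sum_{|\alpha|\geq1}p_\alpha X^\alpha\]
with $p_\alpha\in M_k(U_k)$. Let $L_1,\dots,L_n\in M_m(U_k)$ be the matrices which Lemma~\ref{lem:higman} associates to these coefficients.

Let $B$ be unital and $W\in M_N(B)^n$. A \emph{metric} for $W$ is a positive $\Gamma\in M_N(B)$ with $\Gamma-\hat r(\hat W)^*\,\Gamma\,\hat r(\hat W)>0$. Lemma~\ref{lem:higman} with $v_i=\hat W_i$ and Lemma~\ref{lem:similarity} show that
\begin{equation}\label{eq:test}
1-\sum_{i=1}^n(W_i\otimes L_i)u_{g_i}\text{ is invertible}\iff W\text{ has a metric.}
\end{equation}
Put $Z\coloneqq M_m(U_k)\oplus M_l(Y^+)$ and $z_i\coloneqq(L_i,y_i)$, and let $D,\pi$ be as in Proposition~\ref{prop:coefficient}. Define $d$ as the composition of $\pi$ with the projection $Z\to M_l(Y^+)\cong Y^+$ and the canonical retraction $Y^+\to Y$ in $\EE_G$. From now on pencils are taken with respect to $v_i=z_iu_{g_i}$. By Propositions~\ref{prop:pencils} and~\ref{prop:coefficient}, for unital $B$ the elements of $\PP_1(B,D)$ are the stable homotopy classes of regular pencils over $B$.

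\emph{Step 3: The transformation $\varepsilon$.} A regular pencil $W$ of size $N$ has a metric $\Gamma$ by \eqref{eq:test}. The elements $V_i\coloneqq\Gamma^{1/2}W_i\,g_i(\Gamma^{-1/2})$ satisfy $\hat V_i=\Gamma^{1/2}\hat W_i\Gamma^{-1/2}$ and hence $\|\hat r(\hat V)\|<1$. By Lemma~\ref{lem:rhat} there is an equivariant $*$-homomorphism
\[\rho_{W,\Gamma}\colon C_n\to M_N(\tilde B)\,,\qquad X_i\mapsto\tilde V_i\,.\]
The metrics for $W$ form a convex set, and each of them remains a metric under small perturbations of $W$. By Lemma~\ref{lem:selection}, the homotopy class of $\rho_{W,\Gamma}$ therefore depends neither on $\Gamma$ nor on $W$ within its homotopy class. Block sums of pencils and metrics give block sums of homomorphisms, and the zero pencil gives zero. We obtain group homomorphisms
\[\varepsilon\colon\PP_1(B,D)\to\EE_G(C_n,B)\]
for unital $B$ which are natural under unital $*$-homomorphisms. For general $B$ we define $\varepsilon$ by restricting the map for $B^+$ to the kernels of the maps induced by $B^+\to\C$. By split exactness and (E1) this is a natural transformation on $\EE_G$.

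\emph{Step 4: The formula for $d_*$.} By split exactness it suffices to check it for the class $\zeta$ of a regular pencil $W$ over a unital algebra $B$. The component of $\pi_*\zeta$ in $\PP_1(B,Y^+)$ is the class of $1-\sum(W_i\otimes y_i)u_{g_i}$. Conjugation with $\Gamma^{1/2}$ replaces $W_i$ by $V_i$, and \eqref{eq:corner} replaces $V_i$ by $\tilde V_i$. The result is the image of \eqref{eq:kappan} under $\rho_{W,\Gamma}$. Hence $d_*\zeta=\varepsilon(\zeta)_*\kappa$.

\emph{Step 5: The class $\eta$.} We claim that $x=(x_1,\dots,x_n)$ is a regular pencil over $C^+$. It has the metric $1$, because $\|r_n(\tilde x)\|<1$. Thus \eqref{eq:test} and \eqref{eq:kappaC} show that $1-x\cdot v$ is invertible in $(C^+\otimes Z)\rtimes G$. We have to see that $q\coloneqq(1-x\cdot v)^{-1}-1$ lies in $J_z(C^+)$, and this is where we use $C=SA$.

Both $x\cdot v$ and $q$ are continuous functions $[0,1]\to(A\otimes Z)\rtimes G$ which vanish at the endpoints. The first one takes values in the Banach algebra $I$ spanned by all $av^\alpha$ with $a\in A$ and $|\alpha|\geq1$. The set of all $t$ with $q(t)\in I$ is closed and contains $0$. It is also open, because the invertible elements of $I^+$ form an open set. Hence $q$ belongs to $\mathrm C_0((0,1);I)$, which is the closed span of all $cv^\alpha$ with $c\in C$ and $|\alpha|\geq1$. This proves the claim.

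The pencil $x$ becomes zero under $C^+\to\C$, so its class $\eta$ lies in $\PP_1(C,D)$. Since $\rho_{x,1}=c_n$, we have $\varepsilon(\eta)=c_n$.
\end{proof}

The duality theorems will be deduced from the following reformulation.

\begin{cor}\label{cor:key}
Let $c\in\EE_G(A',A)$ be compact and $\kappa\in\PP(A',Y)$. Then there are a separable $D$, elements $\eta\in\PP(A,D)$ and $d\in\EE_G(D,Y)$, and a natural transformation $\varepsilon\colon\PP(-,D)\to\EE_G(A',-)$ such that $\varepsilon(\eta)=c$ and $\varepsilon(\zeta)_*\kappa=d_*\zeta$ for all $\zeta$.
\end{cor}

\begin{proof}
Identify $A$ in $\EE_G$ with $\tilde C=\colim C_j$ for $C=S^2A$. Then $c=c_jh$ for some $j$ and $h\in\EE_G(A',C_j)$. Apply the proposition to $h_*\kappa\in\PP(C_j,Y)\cong\PP_1(C_j,SY)$ and compose the resulting transformation with $h^*$. Since $S$ is an autoequivalence of $\EE_G$, the resulting algebra and morphism can be written as $SD$ and $Sd$, and $\PP_1(-,SD)\cong\PP(-,D)$.
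\end{proof}

\section{Duality}\label{sec:duality}

\subsection{The dual tower}

Let $A$ be separable. Using (E3) we write $A=\colim A_n$ with compact connecting morphisms $a_n\colon A_n\to A_{n+1}$. In this section $c_n\colon A_n\to A$ denotes the canonical morphisms, which are compact as well.

\begin{lem}\label{lem:tower}
There are separable algebras $D_n$, compact morphisms $d_n\colon D_{n+1}\to D_n$, elements $\eta_n\in\PP(A_{n+1},D_n)$ and natural transformations $\varepsilon_n\colon\PP(-,D_n)\to\EE_G(A_n,-)$ such that
\begin{equation}\label{eq:zigzag}
\varepsilon_n(f_*\eta_n)=fa_n\qquad\text{and}\qquad\varepsilon_{n+1}(\zeta)_*\eta_n=(d_n)_*\zeta
\end{equation}
for all $f\in\EE_G(A_{n+1},B)$ and $\zeta\in\PP(B,D_{n+1})$.
\end{lem}

\begin{proof}
To start, apply Corollary~\ref{cor:key} to $a_0$ and $\kappa=0$. Suppose that $D_n$ and $\eta_n$ have been constructed. By (E3) and continuity of $\PP$, the element $\eta_n$ is the image of some $\kappa\in\PP(A_{n+1},Y)$ under a compact morphism $Y\to D_n$. Apply the corollary to $a_{n+1}$ and $\kappa$, and let $d_n$ be the composition $D_{n+1}\to Y\to D_n$. The first identity follows from $\varepsilon_n(\eta_n)=a_n$ by naturality.
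\end{proof}

We put $\bar\eta_n\coloneqq(c_{n+1})_*\eta_n\in\PP(A,D_n)$. Then \eqref{eq:zigzag} implies
\begin{equation}\label{eq:etas}
\varepsilon_n(\bar\eta_n)=c_n\,,\qquad(d_n)_*\eta_{n+1}=(a_{n+1})_*\eta_n\,,\qquad(d_n)_*\bar\eta_{n+1}=\bar\eta_n\,.
\end{equation}

\begin{thm}\label{thm:milnor}
For every separable $B$ there is a natural exact sequence
\[0\to{\varprojlim}^1\,\PP_1(B,D_n)\to\EE_G(A,B)\to\varprojlim\PP_0(B,D_n)\to0\]
in which the right hand map is $f\mapsto(f_*\bar\eta_n)_n$.
\end{thm}

\begin{proof}
The identities \eqref{eq:zigzag} say that the maps $\EE_G(A_{n+1},B)\to\PP(B,D_n)$, $f\mapsto f_*\eta_n$, form an isomorphism of pro-groups with inverse $(\varepsilon_n)_n$. They hence induce isomorphisms on $\varprojlim$ and $\varprojlim^1$. Now use (E2).
\end{proof}

\begin{thm}\label{thm:full}
Let $A,B$ be separable. Every natural transformation $\theta\colon\PP(A,-)\to\PP(B,-)$ of functors on separable $G$-\Cst-algebras is equal to $f_*$ for some $f\in\EE_G(A,B)$. We have $f_*=0$ if and only if $f$ is a phantom, and $f_*$ is invertible if and only if $f$ is.
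\end{thm}

\begin{proof}
Let us say that $f\in\EE_G(A_n,B)$ \emph{agrees with $\theta$} on $\kappa\in\PP(A_n,Y)$ if $f_*\kappa=\theta((c_n)_*\kappa)$. For each $\kappa$ such an $f$ exists. Indeed, apply Corollary~\ref{cor:key} to $c_n$ and $\kappa$ and put $f\coloneqq\varepsilon(\theta(\eta))$. Then
\[f_*\kappa=d_*\theta(\eta)=\theta(d_*\eta)=\theta(\varepsilon(\eta)_*\kappa)=\theta((c_n)_*\kappa)\,.\]
By taking direct sums of coefficient algebras we can also achieve agreement on finitely many classes at once.

Define $f_n\coloneqq\varepsilon_n(\theta(\bar\eta_n))\in\EE_G(A_n,B)$. Given $\kappa\in\PP(A_n,Y)$, choose $f'\in\EE_G(A_{n+2},B)$ which agrees with $\theta$ on $\eta_{n+1}$ and on the images of $\eta_n$ and $\kappa$. By \eqref{eq:zigzag} we have $f_{n+1}=f'a_{n+1}$ and $f_n=f'a_{n+1}a_n$. It follows that $f_{n+1}a_n=f_n$ and that $f_n$ agrees with $\theta$ on every $\kappa$. By (E2) there is $f\in\EE_G(A,B)$ with $fc_n=f_n$ for all $n$. Then $f_*=\theta$, because $\PP(A,Y)=\varinjlim\PP(A_n,Y)$.

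A morphism $f$ is a phantom if and only if all $fc_n$ vanish, because every compact morphism into $A$ factors through some $c_n$. In that case $f_*=0$ by continuity. The converse follows from $fc_n=\varepsilon_n(f_*\bar\eta_n)$.

Finally, if $f_*$ is invertible, then the cone $N$ of $f$ satisfies $\PP_*(N,-)=0$. Theorem~\ref{thm:milnor} gives $\EE_G(N,N)=0$, so $f$ is invertible.
\end{proof}

\begin{cor}
There is a single separable $G$-\Cst-algebra $D$ such that a morphism in $\EE_G$ is invertible if and only if it induces an isomorphism on $\K_*((-\otimes D)\rtimes G)$.
\end{cor}

\begin{proof}
Take the direct sum of the algebras in Corollary~\ref{cor:countable} and use continuity.
\end{proof}

\begin{thm}\label{thm:colim}
For every separable $Y$, the maps $h\mapsto h_*\bar\eta_n$ induce an isomorphism
$\varinjlim_n\EE_G(D_n,Y)\cong\PP(A,Y)$.
\end{thm}

\begin{proof}
Each element of $\PP(A,Y)$ has the form $(c_n)_*\kappa$. By Theorem~\ref{thm:full} and the symmetry of $\PP$, the natural transformation $\PP(-,D_n)\to\PP(-,Y)$, $\zeta\mapsto\varepsilon_n(\zeta)_*\kappa$, is induced by some $h\in\EE_G(D_n,Y)$. Then $h_*\bar\eta_n=(c_n)_*\kappa$, which shows surjectivity.

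Now let $h_*\bar\eta_n=0$. For some $m>n$ the image $\kappa\in\PP(A_m,D_n)$ of $\eta_n$ then satisfies $h_*\kappa=0$. Let $d\colon D_m\to D_n$ be the connecting morphism. From \eqref{eq:zigzag} and \eqref{eq:etas} we get $d_*\zeta=\varepsilon_m(\zeta)_*\kappa$ for all $\zeta\in\PP(B,D_m)$, and hence $(hd)_*=0$. Thus $hd$ is a phantom, and $hdd_m=0$ because $d_m$ is compact.
\end{proof}

\subsection{Representability of homology theories}

The next theorem is the \Cst-algebraic counterpart of Adams' representability theorem \cite{Adams}. For trivial $G$, Higson's characterization of $\EE$-theory \cite{Higson} shows that it applies to all homotopy invariant, stable, half-exact and countably additive functors from separable \Cst-algebras to countable abelian groups. An example is $\K_0(-\otimes_{\min}A)$ for a separable exact \Cst-algebra $A$.

\begin{thm}\label{thm:brown}
Let $F$ be a homological functor from $\EE_G$ to countable abelian groups which preserves countable direct sums. Then $F\cong\PP(-,D)$ for a separable $G$-\Cst-algebra $D$, which is unique up to isomorphism in $\EE_G$.
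\end{thm}

\begin{proof}
Uniqueness follows from Theorem~\ref{thm:full}. For existence, note that $F$ preserves sequential colimits. A pair $(X,h)$ with $h\in F(X)$ defines a natural transformation $\EE_G(X,-)\to F$. By a \emph{refinement} we mean a pair $(X',h')$ together with a morphism $t\colon X'\to X$ such that $t_*h'=h$. The following refinements are available.
\begin{enumerate}
\item[(i)] Given $h_1\in F(Y)$, we can bring it into the image of the transformation by taking $X'=X\oplus Y$ and $h'=(h,h_1)$.
\item[(ii)] Given $f\colon X\to Y$ with $f_*h=0$, we can achieve $ft=0$ by taking for $X'$ the fibre of $f$.
\item[(iii)] By (E3) there is a refinement with $t$ compact. By Corollary~\ref{cor:key}, $t^*$ then factors as $\EE_G(X,-)\to\PP(-,D')\to\EE_G(X',-)$ for some separable $D'$.
\end{enumerate}
Starting with $(0,0)$ we construct a sequence of refinements $(X_k,h_k)$. For even $k$ we pass to $X_{k+1}$ by (iii) and call the resulting algebra $D'_k$. The odd steps are used for the following tasks, where $Y$ runs through the countable set $\cS$ of Corollary~\ref{cor:countable}. We apply (i) to each element of $F(Y)$. We apply (ii) to each $f\colon X_{k+1}\to Y$ which lies in the image of $\PP(Y,D'_k)$ and satisfies $f_*h_{k+1}=0$, after precomposing it with the connecting morphism from the current stage. Each even step adds only countably many tasks, so a diagonal enumeration takes care of all of them.

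By construction,
\[\varinjlim_{k\text{ even}}\PP(-,D_k')\cong\varinjlim_k\EE_G(X_k,-)\to F\]
is bijective on $\cS$. Both sides preserve sequential colimits, so it is bijective everywhere. By Theorem~\ref{thm:full} the connecting maps on the left are induced by morphisms $D'_k\to D'_{k+2}$, and we take $D\coloneqq\colim D'_k$.
\end{proof}

\subsection{Spectra and non-separable \Cst-algebras}

Bunke and D\"unzinger \cite{BD} define the $\EE$-theory of arbitrary $G$-\Cst-algebras as a functor into the presentable stable $\infty$-category $\bE^G=\operatorname{Ind}_{\aleph_1}(\bE^G_\sep)$. It is universal among the functors into cocomplete stable $\infty$-categories which are homotopy invariant, equivariantly stable and exact and preserve filtered colimits. We call a spectrum valued functor with these properties a \emph{continuous homology theory}. They form the $\infty$-category
\[\bH^G\simeq\operatorname{Fun}^{\colim}(\bE^G,\mathbf{Sp})\,,\]
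which is the dual of $\bE^G$. By restriction, it is a full subcategory of the exact functors $\bE^G_\sep\to\mathbf{Sp}$, closed under colimits. The universal property yields a colimit preserving functor
\[\Phi\colon\bE^G\to\bH^G\,,\qquad A\mapsto\mathbf K((A\otimes-)\rtimes G)\,,\]
where $\mathbf K$ is the $\K$-theory spectrum. We write $\map$ for mapping spectra.

\begin{thm}\label{thm:selfdual}
The functor $\Phi$ is an equivalence. In particular, for arbitrary $G$-\Cst-algebras $A,B$, the $\EE$-theory spectrum $\map(A,B)$ is the spectrum of natural transformations $\mathbf K((A\otimes-)\rtimes G)\to\mathbf K((B\otimes-)\rtimes G)$.
\end{thm}

\begin{proof}
Let $A$ be separable and use the notation of Lemma~\ref{lem:tower}. By the Yoneda lemma, $\eta_n$ defines a morphism $\map(D_n,-)\to\Phi(A_{n+1})$ of exact functors on $\bE^G_\sep$. Choosing homotopies for the middle identities in \eqref{eq:etas} turns these into a morphism of sequences. Its colimit
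$\colim_n\map(D_n,-)\to\Phi(A)$
is an equivalence by Theorem~\ref{thm:colim}. Consequently,
\begin{equation}\label{eq:maps}
\map(\Phi(A),H)\simeq\lim_nH(D_n)\qquad\text{for all }H\in\bH^G\,.
\end{equation}

For separable $B$, the composition
\[\lim_n\map(A_{n+1},B)\simeq\map(A,B)\xrightarrow{\Phi}\map(\Phi(A),\Phi(B))\simeq\lim_n\Phi(B)(D_n)\]
is the limit of a morphism of towers which is given by $f\mapsto f_*\eta_n$ on homotopy groups. This is a pro-isomorphism by \eqref{eq:zigzag}, so the composition is an equivalence. By \eqref{eq:maps}, both $\map(A,B)$ and $\map(\Phi(A),\Phi(B))$ preserve $\aleph_1$-filtered colimits in $B$, so they agree for all $B\in\bE^G$. Both turn colimits in $A$ into limits, so they agree for all $A\in\bE^G$, too. Thus $\Phi$ is fully faithful.

By the adjoint functor theorem, $\Phi$ has a right adjoint. Let $H$ be the cofibre of the counit at some object of $\bH^G$. Then $\map(\Phi(D),H)=0$ for all $D$, and we have to show $H=0$. For separable $D$, Theorem~\ref{thm:colim} and the Milnor sequence of \eqref{eq:maps} show that every natural transformation $\PP(D,-)\to\pi_0H$ lifts to a morphism $\Phi(D)\to H$. Hence all of these transformations vanish.

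Let $A$ be separable and $h\in\pi_0H(A)$. Then $h=(c_n)_*h_n$ for some $n$ and $h_n\in\pi_0H(A_n)$. The natural transformation $\PP(-,D_n)\to\pi_0H$, $\zeta\mapsto\varepsilon_n(\zeta)_*h_n$, maps $\bar\eta_n$ to $h$. Thus $h=0$. Since $H$ is exact, it follows that $H=0$.
\end{proof}

For trivial $G$, every object of $\bE$ is represented by a \Cst-algebra \cite{BDprod}. Hence every continuous homology theory is equivalent to $\mathbf K(A\otimes-)$ for an actual, possibly non-separable, \Cst-algebra $A$.

\section{Two applications}\label{sec:applications}

\begin{cor}
Two unital Kirchberg algebras $A,B$ are isomorphic if and only if there is a natural isomorphism $\K_0(A\otimes-)\cong\K_0(B\otimes-)$ of functors on separable \Cst-algebras which maps $[1_A]$ to $[1_B]$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:full} such an isomorphism is induced by an $\EE$-equivalence. This is a $\KK$-equivalence, because $A$ and $B$ are nuclear. It preserves the class of the unit, so $A\cong B$ by the Kirchberg--Phillips theorem \cite{Phillips}. The converse is clear.
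\end{proof}

Meyer and Nest \cite{MN} construct a Dirac morphism $\mathsf D\in\KK^G(\mathsf P,\C)$, where $\mathsf P$ is built from algebras induced from finite subgroups and $\mathsf D$ is invertible after restriction to each finite subgroup. They identify the Baum--Connes assembly map with coefficients in $B$, for the full as well as for the reduced crossed product, with the map induced by $\mathsf D\otimes\id_B$. It does not matter whether one uses the minimal or the maximal tensor product here, because $\mathsf D\otimes\id_B$ is characterized by the two properties just mentioned.

\begin{cor}
The assembly map $\K_*^{\mathrm{top}}(G;B)\to\K_*(B\rtimes G)$ for the full crossed product is bijective for all separable $B$ if and only if $\mathsf D$ is invertible in $\EE_G$. If this is the case and $G$ is exact, then $G$ also satisfies the usual Baum--Connes conjecture with coefficients.
\end{cor}

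\begin{proof}
The assembly map is $\mathsf D_*\colon\PP_*(\mathsf P,B)\to\PP_*(\C,B)$, so the first claim follows from Theorem~\ref{thm:full}. For exact $G$ the reduced crossed product descends to a functor on $\EE_G$ \cite{GHT}, which then maps $\mathsf D\otimes\id_B$ to an isomorphism.
\end{proof}

\section{Rigidity and property (T)}\label{sec:rigid}

In this section $G$ is trivial. A morphism $c\colon A'\to A$ in $\bE$ is of \emph{trace class} if there are an object $Z$ and morphisms $\xi\colon\C\to Z\otimes A$ and $e\colon A'\otimes Z\to\C$ with $c=(e\otimes\id_A)\circ(\id_{A'}\otimes\,\xi)$. We may take $Z$ to be a separable \Cst-algebra, because $\K$-theory preserves filtered colimits. In a rigid category every compact morphism is of trace class (see \cite{Ramzi,Efimov}). We disprove this for $\bE$ by means of a Kazhdan projection, in the spirit of Skandalis' obstruction to $\K$-nuclearity \cite{Skandalis}.

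Let $\Lambda=\mathrm{SL}_3(\Z)$ and $Q=\mathrm C^*(\Lambda)$. Choose irreducible unitary representations $\pi_n$ of $\Lambda$ of finite dimensions $m_n\to\infty$. Put $\lambda=1/100$. By property (T) there is a finitely supported probability measure $\mu$ on $\Lambda$ such that $\sum\mu(\gamma)u_\gamma$ has distance at most $\lambda$ from the Kazhdan projection in $Q$.

\begin{lem}\label{lem:ghost}
For any compact operators $T_\gamma$ of norm at most $1$ we have
\[\limsup_{n\to\infty}\Bigl\|\sum_\gamma\mu(\gamma)\,T_\gamma\otimes\pi_n(\gamma)\Bigr\|^2\leq\lambda\,.\]
\end{lem}

\begin{proof}
We may assume that all $T_\gamma$ lie in $M_N(\C)$. Consider two unit vectors in $\C^N\otimes\C^{m_n}$ as Hilbert--Schmidt operators $X,Y\colon\C^N\to\C^{m_n}$. The operators $\rho=(XX^*)^{1/2}$ and $\sigma=(YY^*)^{1/2}$ have Hilbert--Schmidt norm $1$ and rank at most $N$. For a contraction $T$ and a unitary $U$, H\"older's inequality gives
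\[|\langle(T\otimes U)X,Y\rangle|\leq\|\sigma U\rho\|_1\leq\|\sigma^{1/2}\|_4\,\|\sigma^{1/2}U\rho^{1/2}\|_2\,\|\rho^{1/2}\|_4=\Tr(\sigma U\rho U^*)^{1/2}\,.\]
In the representation of $\Lambda$ on $M_{m_n}(\C)$ by conjugation, the Kazhdan projection acts as the projection onto the scalars. Therefore
\[\sum_\gamma\mu(\gamma)\Tr\bigl(\sigma\pi_n(\gamma)\rho\,\pi_n(\gamma)^*\bigr)\leq\lambda+\frac{\Tr(\sigma)\Tr(\rho)}{m_n}\leq\lambda+\frac N{m_n}\,,\]
and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{thm}\label{thm:notrigid}
Let $C=SQ$ and let $c_j\colon C_j\to C$ be as in Section~\ref{sec:presentations}. Then all $c_j$ are compact, but for large $j$ they are not of trace class. In particular, $\bE$ is not rigid.
\end{thm}

\begin{proof}
Take $\eta,\varepsilon$ from Proposition~\ref{prop:key}. For $f\colon C\to\colim B_k$, the class $f_*\eta$ comes from some $B_k$, and hence so does $fc_j=\varepsilon(f_*\eta)$. Thus $c_j$ is compact.

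Let $q\in Q\otimes Q$ be the image of the Kazhdan projection under $u_\gamma\mapsto u_\gamma\otimes u_\gamma$ and let $s(t)=e^{2\pi it}-1$. Then $1+s\otimes q$ is a unitary in $(C\otimes Q)^+$. For large $j$ there are $a_\gamma\in C_j$ of norm at most $2$ with $\|c_j(a_\gamma)-s\otimes u_\gamma\|\leq\lambda$ for all $\gamma$ in the support of $\mu$. Put
\[a\coloneqq\sum_\gamma\mu(\gamma)\,a_\gamma\otimes u_\gamma\in C_j\otimes Q\,.\]
The image of $1+a$ is $3\lambda$-close to $1+s\otimes q$. After increasing $j$, the element $1+a$ is thus invertible with $\|(1+a)^{-1}\|\leq2$.

Embed $C$ into the unital algebra $Q'=\mathrm C(S^1)\otimes Q$. Let
\[\tau_n\colon\K_1(Q'\otimes Q)\to\K_1(\mathrm C(S^1))=\Z\]
be induced by $\bar\pi_n$ on the first copy of $Q$ and $\pi_n$ on the second. Since $(\bar\pi_n\otimes\pi_n)(q)$ has rank one, we have $\tau_n((c_j)_*[1+a])\neq0$ for all $n$.

Suppose that $c_j$ is of trace class. Replacing $Z$ by a matrix algebra over $Z^+$, we find a unital $Z$, a class $e\in\EE(C_j\otimes Z,\C)$ and projections $p,p'\in Z\otimes Q'$ such that
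\[(c_j)_*[1+a]=e_*[1+a\otimes p]-e_*[1+a\otimes p']\in\K_1(Q'\otimes Q)\,.\]
Here and below we suppress permutations of tensor factors. We reach a contradiction by showing that $\tau_n(e_*[1+a\otimes p])=0$ for any projection $p$ and all large $n$.

The class $e$ is represented by an asymptotic morphism $\varphi$ from $\mathrm C_0(\R^2)\otimes C_j\otimes Z$ to $\Kom$ \cite{CH,DL94}. Write the Bott element as $[b]-[b']$ with projections $b,b'\in M_2(\mathrm C_0(\R^2)^+)$ whose difference vanishes at infinity. Then $e_*[1+a\otimes p]$ is obtained by applying $\varphi\otimes\id$ to the class of
\[(1+b\otimes a\otimes p)(1+b'\otimes a\otimes p)^{-1}=1+y\,.\]
With $v\coloneqq(b-b')\otimes a\otimes1$ we have $y=v\,p\,(1+b'\otimes a\otimes p)^{-1}$, and therefore $yy^*\leq4vv^*$.

Let $y_t,v_t\in M_2(\Kom)\otimes Q'\otimes Q$ be continuous families representing the images of $y,v$ under $\varphi\otimes\id$. We can take $v_t=\sum\mu(\gamma)\,T_\gamma(t)\otimes1\otimes u_\gamma$ with compact operators $T_\gamma(t)$ of norm at most $2$. Fix $t$ so large that $1+y_t$ is invertible and represents $e_*[1+a\otimes p]$, and that $y_ty_t^*\leq4v_tv_t^*+\lambda$. By Lemma~\ref{lem:ghost},
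\[\limsup_{n\to\infty}\|(\bar\pi_n\otimes\pi_n)(y_t)\|^2\leq17\lambda<1\,.\]
Hence $\tau_n[1+y_t]=0$ for large $n$.
\end{proof}

In particular, the transformations $\varepsilon$ of Proposition~\ref{prop:key} are in general not products with a $\K$-homology class of $C_j\otimes D$, so the duality of Section~\ref{sec:duality} could not have been obtained from such classes.

\end{document}
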